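\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs}

\newtheorem{theo}{Theorem}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\medskip\noindent{\it - #1}}

\begin{document}

\title[Dimension-free Sobolev regularity of monotone maps]{Dimension-free Sobolev regularity\\ of monotone transport maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Caffarelli's contraction theorem bounds the derivative of a monotone transport map globally and independently of the dimension, but it involves two derivatives of the densities. The Sobolev theory of the Monge-Amp\`ere equation involves none, but it is local and depends on the dimension. We show that, after arbitrary bounded measurable perturbations of the two potentials in the contraction theorem, the derivative of the map is at most the identity plus a matrix whose Hilbert-Schmidt norm is in $L^p$. The exponent $p>1$ and the bound depend only on the size of the perturbation. As a consequence, the Monge-Amp\`ere equation on the Wiener space has a Sobolev solution for all measurable densities bounded away from zero and infinity.
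\end{abstract}

\maketitle

Let $\mu$ and $\nu$ be absolutely continuous probability measures on $\R^n$. There is a lower semicontinuous convex function $u$ whose gradient $T=\nabla u$, the \emph{Brenier-McCann map}, sends $\mu$ to $\nu$ \cite{Mc95}. The inverse of $T$ is the gradient of the Legendre transform $u^*$, and the pointwise Hessian $D^2u$ solves the Monge-Amp\`ere equation $\mu$-a.e. \cite{Mc97}. Two quite different kinds of estimates on $D^2u$ are available.

Those of the first kind need no smoothness of the data. A strictly convex solution of $e^{-\delta}\le \det D^2u\le e^{\delta}$ belongs to $W^{2,p}_{\rm loc}$ when $\delta$ is small in terms of $n$ and $p$, by a theorem of Caffarelli \cite{Caf90}. For arbitrary $\delta$ it belongs to $W^{2,1+\epsilon}_{\rm loc}$, by the work of De Philippis, Figalli, Savin and Schmidt \cite{DF,DFS,Sch}. The exponent has to depend on $\delta$ \cite{Wang}, and in the plane the threshold was recently shown to be $\coth(\delta/2)$ \cite{LYYZ}. Cordero-Erausquin and Figalli \cite{CF} made this theory applicable to measures with unbounded supports (see also \cite{FJ}). The resulting estimates hold on compact sets. They rest on John's lemma, on coverings by sections, and on a doubling property that already fails at infinity for the Gaussian measure, and all three ingredients deteriorate with the dimension.

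Those of the second kind are global and dimension-free, which is what one needs for functional inequalities or in infinite dimension. The model is Caffarelli's contraction theorem \cite{Caf00,Kol11}: the map between two probability measures
\begin{equation}\label{ref}
\mu_0=e^{-V}dx,\qquad \nu_0=e^{-W}dy,\qquad\text{with}\quad D^2V\le I\le D^2W,
\end{equation}
is $1$-Lipschitz. Perturbations of this result were studied in \cite{CFJ}, and Gw\'o\'zd\'z \cite{Gw} recently obtained dimension-free Lipschitz bounds when Lipschitz functions are added to $V$ and $W$. Dimension-free Sobolev bounds were proved by Kolesnikov \cite{Kol13}, Bogachev and Kolesnikov \cite{BK13}, and Fang and Nolot \cite{FN}, in terms of quantities such as the Fisher information. All these Hessian estimates use derivatives of the densities.

In this note we prove Sobolev estimates that at the same time:
\begin{enumerate}
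\item apply to densities that are merely measurable;
\item hold on the whole space, with exponents and constants independent of $n$.
\end{enumerate}
In \eqref{ref} it is understood that $|x|^2/2-V$ is finite and convex, and that $W-|y|^2/2$ is convex and lower semicontinuous, possibly with the value $+\infty$. For a symmetric matrix $A$ we write $|A|$ for its Hilbert-Schmidt norm, $\|A\|$ for its operator norm, and $A_+$ for its positive part. We measure the failure of a matrix $H\geq0$ to be a contraction by
$$
\Psi(H):=|(H-I)_+|,\qquad \Phi(H):=\log\bigl(1+\Psi(H)\bigr).
$$
Note that $\|H\|\le 1+\Psi(H)$.

\begin{theo}\label{main}
There is a numerical constant $C_0$ with the following property. Let $n\ge1$, let $\mu_0,\nu_0$ be probability measures on $\R^n$ satisfying \eqref{ref}, and let $T=\nabla u$ be the Brenier-McCann map between two probability measures $\mu=F\mu_0$ and $\nu=G\nu_0$.
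\begin{enumerate}
\item[(i)] Assume that $\|\log F\|_{L^\infty(\mu_0)}+\|\log G\|_{L^\infty(\nu_0)}\le\delta$ for some $\delta\in(0,\infty)$, and set $p:=\coth(C_0\delta)>1$. Then $u\in W^{2,p}_{\rm loc}(\R^n)$ and
\begin{equation}\label{est1}
\int \|D^2u\|^p\,d\mu\le\int\bigl(1+\Psi(D^2u)\bigr)^p\,d\mu\le C_0e^{C_0\delta}.
\end{equation}
\item[(ii)] Assume that $G\equiv1$, let $F\geq0$ be arbitrary, and set $h_p:=\max\{\log F,-p\}$. Then the pointwise Hessian of $u$ satisfies
\begin{equation}\label{est2}
\|\Phi(D^2u)\|_{L^p(\mu)}\le C_0\,\frac{p^2}{p-1}\,\|h_p\|_{L^p(\mu+\mu_0)}\qquad\forall\,p\in(1,\infty),
\end{equation}
and $t\,\mu(\{\Phi(D^2u)>t\})\le C_0\|h_1\|_{L^1(\mu+\mu_0)}$ for all $t>0$.
\end{enumerate}
\end{theo}

\begin{rem}
Part (i) is a global and dimension-free counterpart of both the $W^{2,1+\epsilon}$ estimate ($\delta$ large) and the $W^{2,p}$ estimate ($\delta$ small), and it reduces to the contraction theorem as $\delta\to0$. To our knowledge, even the finiteness of the integrals in \eqref{est1} for some $p>1$ is new for Gaussian measures in a fixed dimension $n\ge2$.
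\end{rem}

\begin{rem}\label{scaling}
By scaling, if $D^2V\le\Lambda I$ and $D^2W\ge\lambda I$ with $\lambda,\Lambda>0$, the theorem applies to $\sqrt{\lambda/\Lambda}\,D^2u$. Part (i) also covers any log-concave $\nu_0$ whose support has diameter $D<\infty$, such as the uniform measure on a convex body. Indeed, adding $|y-y_0|^2/(2D^2)$ to $W$, with $y_0$ in the support, gives $\lambda=D^{-2}$ and increases $\delta$ by at most $1/2$.
\end{rem}

\begin{rem}
Part (ii) is a nonlinear Calder\'on-Zygmund inequality, with no restriction on the support of $\mu$. Let $\mu_0=\nu_0=\gamma$ be the standard Gaussian measure, and let $\cL:=\Delta-x\cdot\nabla$. If $u=|x|^2/2\pm\varepsilon\varphi$ with $\varphi\in C^\infty_c$, then $\log F=\pm\varepsilon\cL\varphi+O(\varepsilon^2)$. So, as $\varepsilon\to0$, \eqref{est2} becomes Meyer's inequality $\|D^2\varphi\|_{L^p(\gamma)}\le C_p\|\cL\varphi\|_{L^p(\gamma)}$ \cite{Mey}. The logarithm in $\Phi$ cannot be removed: for $n=1$ and $F=2\cdot1_{(0,\infty)}$ the map is unbounded near the origin, so $u''\notin L^1(\mu)$.
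\end{rem}

Our main application is in infinite dimension. Let now $\gamma$ be the standard Gaussian measure on $\R^{\N}$, and let $W^{2,p}(\gamma)$ be the usual Gaussian Sobolev space, in which gradients take values in $\ell^2$ and Hessians are Hilbert-Schmidt operators \cite[Chapter 5]{Bog}. Feyel and \"Ust\"unel \cite{FU04} proved that, between two measures that are absolutely continuous with respect to $\gamma$, the optimal plan for the cost $|x-y|^2_{\ell^2}$ is unique and induced by a map whenever its cost is finite. Second order Sobolev regularity of the potential is known under log-concavity \cite{FU06} or differentiability \cite{BK13,FN} assumptions on the densities. Without them, the Monge-Amp\`ere equation was available only in a generalized sense \cite{FU04,BK05}.

\begin{cor}\label{wiener}
Let $F,G$ be measurable probability densities with respect to $\gamma$ on $\R^\N$, with $\|\log F\|_\infty+\|\log G\|_\infty\le\delta$, and let $p:=\coth(C_0\delta)$. Then the optimal map from $F\gamma$ to $G\gamma$ has the form $T(x)=x+\nabla\varphi(x)$ with $\varphi\in W^{2,p}(\gamma)$, the norm of $D^2\varphi$ in $L^p(\gamma)$ is bounded in terms of $\delta$, and
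\begin{equation}\label{MAW}
F=G(T)\,{\det}_2(I+D^2\varphi)\,\exp\Bigl(\cL\varphi-\frac12|\nabla\varphi|^2\Bigr)\qquad\text{$\gamma$-a.e.}
\end{equation}
Here ${\det}_2$ is the Carleman-Fredholm determinant.
\end{cor}

\begin{rem}
The appendix shows that the Hilbert-Schmidt norm in \eqref{est1} cannot be replaced by any stronger Schatten norm, and that no such estimate holds for $p>\coth(\delta/2)$. Thus the exponent is optimal up to the value of $C_0$. We do not determine the best value of this constant.
\end{rem}

The idea of the proof is to replace coverings by an obstacle problem. At each level $t$ we consider the smallest convex function $v\ge u$ that has $\Phi(D^2v)\le t$ and obeys an upper bound on its Jacobian. The key point is that $v$ inherits from $u$ a \emph{lower} bound on its Jacobian. An entropy inequality then shows that $D^2u$ and $D^2v$ are comparable on most of the set $\{v>u\}$. This gives a good-$\lambda$ inequality as in \cite{BG} and a reverse inequality as in \cite{Geh}.

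Several ingredients have classical models. The entropy inequality is known \cite{CE,Kol04,BK05}. Without the constraint on the Hessian, our obstacle problems are Monge-Amp\`ere versions of partial balayage \cite{GS}, close to those in \cite{CM}. In the linear theory, obstacle problems were used to obtain dimension-free weak type $(1,1)$ bounds in \cite{OSS}. Finally, Step 3 below combines the averaging of envelopes from \cite{BT} with the mechanism of \cite{Caf00}; see \cite{DS} for a related use of averages.

\medskip

We first collect the notation and the elementary facts that will be used.

Let $Y$ be the interior of $\{W<\infty\}$, and let $\nabla u_0$ be the monotone map from $\mu_0$ to $\nu_0$. By the contraction theorem, $0\le D^2u_0\le I$.\footnote{The case of nonsmooth $V$ and $W$ follows from the smooth one. Mollify $V$, replace $W-|y|^2/2$ by a mollification of its inf-convolution with $j|y|$, and normalize. This preserves \eqref{ref}, and the maps converge by the uniqueness of the cyclically monotone coupling \cite{Mc95}.} We set
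$$
\cC:=\{w:\R^n\to\R\ \text{convex}\,:\,w-u_0\ \text{is bounded}\}.
$$
Functions in $\cC$ grow at most quadratically. Their Legendre transforms, like $u_0^*$, are finite on $Y$.

For a convex function $w$, the symbol $D^2w$ stands for the pointwise Hessian unless otherwise stated. The gradients and the Hessians of two convex functions agree a.e. on the set where the functions are finite and equal. Define
$$
\M_w(A):=\nu_0(\partial w(A)),\qquad J_w:=e^{V-W(\nabla w)}\det D^2w .
$$
Then $\M_w$ is a Borel measure of mass at most one, and it equals $(\nabla w^*)_\#\nu_0$ when $w^*$ is finite on $Y$. By the area formula, its absolutely continuous part is $J_w\mu_0$ in the interior of the domain of $w$ (see \cite{Mc97}). For finite $w$ and $\kappa>0$,
\begin{equation}\label{dual}
J_w\ge\kappa\ \text{ a.e.}\quad\Longleftrightarrow\quad\M_w\ge\kappa\mu_0\quad\Longleftrightarrow\quad\kappa\,(\nabla w)_\#\mu_0\le\nu_0 .
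\end{equation}
For the second equivalence, test one inequality on $(\nabla w)^{-1}(B)$ and the other on $\partial w(A)$.

To compare two lower semicontinuous convex functions $v,w$ whose Legendre transforms are finite on $Y$, we use that
\begin{equation}\label{young}
v(x)+v^*(y)=x\cdot y\le w(x)+w^*(y)\qquad\text{whenever } y\in\partial v(x).
\end{equation}
This has three consequences.

First, let $v\wedge w:=(\max\{v^*,w^*\})^*$ be the convex envelope of $\min\{v,w\}$. By \eqref{young}, $\nabla v^*$ maps $\{v^*\ge w^*\}$ into $\{v\le w\}$, and $\nabla w^*$ maps $\{w^*>v^*\}$ into $\{w<v\}$. Hence
\begin{equation}\label{glue}
\M_{v\wedge w}\le 1_{\{v\le w\}}\M_v+1_{\{w<v\}}\M_w .
\end{equation}

Second, set $\rho(v,w):=\nu_0(\{v^*\ne w^*\})$, a quantity that satisfies the triangle inequality. The image of $1_{\{v^*=w^*\}}\nu_0$ under $\nabla v^*$ has mass $1-\rho(v,w)$, is concentrated on $\{v=w\}$, and lies below both $\M_v$ and $\M_w$. Therefore $|\M_v(A)-\M_w(A)|\le\rho(v,w)$ for all $A$. If both measures are absolutely continuous, we also get
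\begin{equation}\label{transfer}
\M_v(\{\Phi(D^2v)>t\})\le\M_w(\{\Phi(D^2w)>t\})+\rho(v,w)\qquad\forall\,t.
\end{equation}

Third, let $v\ge w$ belong to $\cC$, with $\M_v$ absolutely continuous, and let $E:=\{v>w\}$. Then
\begin{equation}\label{contact}
\M_v=\M_w\ \text{ on }\R^n\setminus E,\qquad \M_v(E)=\rho(v,w)=\M_w(E).
\end{equation}
Indeed, outside $E$ we have $\partial w\subset\partial v$, so both measures are absolutely continuous there, and their densities agree. It follows that $\M_v(E)=\M_w(E)$, while \eqref{young} gives $\M_v(E)\le\rho(v,w)\le\M_w(E)$.

Finally, we need some inequalities between matrices. Since
\begin{equation}\label{psidual}
\Psi(H)=\sup\{\tr(A(H-I))\,:\,A>0,\ |A|\le1\},
\end{equation}
the function $\Psi$ is convex, nondecreasing, and $1$-Lipschitz for $|\cdot|$. Given $H,H'>0$, set
$$
N(H,H'):=H^{-1/2}H'H^{-1/2},\qquad \cE(N):=\tr(N-I)-\log\det N\geq 0 .
$$
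Write $N=N(H,H')$, $b:=|(N-I)_+|$ and $d:=|\log N|$. Note that $d$ is symmetric in $H,H'$, and that $b\le|N-I|\le e^d-1$. From $H'\le H+H^{1/2}(N-I)_+H^{1/2}$ and $\|H\|\le1+\Psi(H)$ we obtain
\begin{equation}\label{mat1}
1+\Psi(H')\le(1+\Psi(H))(1+b),\qquad\text{hence}\qquad|\Phi(H')-\Phi(H)|\le d .
\end{equation}
Also, $e^r-1-r\ge\frac{r^2}{2+|r|}$ on $\R$ and $r-\log(1+r)\ge\frac{r^2}{2(1+r)}$ on $[0,\infty)$. Summing over the eigenvalues gives $\cE(N)\ge \frac{d^2}{2+d}$ and $\cE(N)\ge\frac{b^2}{2(1+b)}$, so that
\begin{equation}\label{mat2}
\frac{d^2}{2+d}\le\cE(N),\qquad b\le\sqrt{2\cE(N)}+2\cE(N).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
In Steps 2--5 we work in the class $\cC$, and in Step 6 we reduce to it. The letter $C$ denotes numerical constants.

\step{Step 1: the entropy inequality.}
Let $v,w$ be finite convex functions such that $\log J_v$ and $\log J_w$ are bounded and $\int J_v\,d\mu_0=1$. Set $N:=N(D^2v,D^2w)$. Then
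\begin{equation}\label{entropy}
\int\Bigl(\cE(N)+\frac12|\nabla v-\nabla w|^2\Bigr)J_v\,d\mu_0\le\int\log\Bigl(\frac{J_v}{J_w}\Bigr)J_v\,d\mu_0 .
\end{equation}
To see this, let $w_\theta:=(1-\theta)v+\theta w$ for $\theta\in(0,1)$. The uniform convexity of $W$ gives
$$
\log\frac{J_{w_\theta}}{J_v}\ge\theta\log\frac{J_w}{J_v}+\Bigl[\log\det\bigl(I+\theta(N-I)\bigr)-\theta\log\det N+\frac{\theta(1-\theta)}2|\nabla v-\nabla w|^2\Bigr],
$$
and the bracket is nonnegative. The integral of the left-hand side against $J_v\mu_0$ is at most $\int(J_{w_\theta}-J_v)\,d\mu_0\le0$. Dividing by $\theta$ and letting $\theta\to0$, we get \eqref{entropy} from Fatou's lemma.

\step{Step 2: two obstacle problems.}
For $t>0$ and $A>0$, let $\sigma_t(A):=\tr A+(e^t-1)|A|$, and let $\xi_A$ be a centered Gaussian vector with covariance $A$. We say that a continuous function $g$ of at most quadratic growth satisfies $({\rm H}_t)$ if
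$$
\E\,g(x+\xi_A)\le g(x)+\tfrac12\sigma_t(A)\qquad\forall\,x\in\R^n,\ A>0 .
$$
Since $\sigma_t$ is $1$-homogeneous, this is equivalent to
\begin{equation}\label{super}
\tr(AD^2g)\le\sigma_t(A)\quad\text{in the sense of distributions,}\qquad\forall\,A>0 .
\end{equation}
By \eqref{psidual}, a convex $g$ satisfies $({\rm H}_t)$ if and only if $g\in C^{1,1}$ and $\Phi(D^2g)\le t$ a.e. In particular $u_0$ does. The first formulation shows that $({\rm H}_t)$ is preserved by minima, translations and convex combinations. It also passes to the convex envelope of $g$ (when this is finite), which is the infimum of the functions $\sum\theta_ig(\cdot+z_i)$ over convex combinations with $\sum\theta_iz_i=0$. By convention, $({\rm H}_\infty)$ is the empty condition.

We claim the following.
\begin{enumerate}
\item[(A)] Let $w\in\cC$, $\kappa>1$ and $t\in(0,\infty]$. There is a smallest $v\in\cC$ such that $v\ge w$, $\M_v\le\kappa\mu_0$, and $({\rm H}_t)$ holds. At a.e. point of $\{v>w\}$, either $J_v=\kappa$ or $\Phi(D^2v)=t$.
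\item[(B)] Let $v\in\cC$ with $\M_v$ absolutely continuous, and let $\kappa\in(0,1)$. There is a largest $\phi\in\cC$ such that $\phi\le v$ and $\M_\phi\ge\kappa\mu_0$. It satisfies $\M_\phi=\kappa\mu_0$ on $\{\phi<v\}$, and $\M_\phi=\M_v$ elsewhere.
\end{enumerate}

The family in (A) contains $u_0+c$ for $c$ large, and it is stable under $\wedge$ by \eqref{glue}. It is also stable under decreasing limits: if $v_j\downarrow v$ then $v_j^*\uparrow v^*$, so $\nabla v_j^*\to\nabla v^*$ a.e. in $Y$ and $\M_{v_j}\to\M_v$ weakly. A decreasing sequence that converges to the infimum of the family on a countable dense set thus produces its smallest element $v$.

Suppose that, at some point $x_0$ of twice differentiability of $v$, we have
$$
v(x_0)>w(x_0),\qquad J_v(x_0)<\kappa,\qquad\Phi(D^2v(x_0))<t .
$$
Let $q$ be the sum of the second order Taylor polynomial of $v$ at $x_0$ and of $\eta(|x-x_0|^2-r^2/2)$. Choose first $\eta>0$ and then $r>0$ small. Recalling that $e^{-W}$ is upper semicontinuous, we obtain $q>w$, $J_q<\kappa$ and $\Phi(D^2q)<t$ on $\overline B_r(x_0)$. Moreover $q>v$ near $\partial B_r(x_0)$, and $q(x_0)<v(x_0)$. Extend $q$ by $+\infty$ outside the closed ball. Then $\M_{v\wedge q}\le\kappa\mu_0$ by \eqref{glue}. Also, $\min\{v,q\}$ satisfies \eqref{super}, because superharmonicity is a local property that is preserved by minima. Hence $v\wedge q$ belongs to the family, contradicting the minimality of $v$. This proves (A).

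The family in (B) contains $u_0-c$ for $c$ large. By \eqref{dual}, it is stable under maxima and increasing limits, so it has a largest element $\phi$. Let $E:=\{\phi<v\}$ and $E^*:=\{y\in Y:\phi^*(y)>v^*(y)\}$. By \eqref{dual}, the measure $(\nabla\phi)_\#\mu_0$ is absolutely continuous, and its density $e^{-V(\nabla\phi^*)}\det D^2\phi^*$ is at most $\kappa^{-1}e^{-W}$.

If this inequality were strict at a point $y_0\in E^*$ where $\phi^*$ is twice differentiable, we could construct $q$ as above, now from $\phi^*$, in a small ball around $y_0$ contained in $Y$, and with $q>v^*$. Then $\max\{\phi,q^*\}\le v$. By \eqref{glue} with the two spaces exchanged, the gradient of this maximum would send $\kappa\mu_0$ to a measure below $\nu_0$. Since $q(y_0)<\phi^*(y_0)$, this contradicts the maximality of $\phi$.

Thus $\kappa\mu_0((\nabla\phi)^{-1}(E^*))=\nu_0(E^*)$. Now $(\nabla\phi)^{-1}(E^*)\subset E$ by \eqref{young}, and $\nu_0(E^*)=\M_\phi(E)$ by \eqref{contact}. Hence $\M_\phi(E)\le\kappa\mu_0(E)$, which forces $\M_\phi=\kappa\mu_0$ on $E$. The last assertion in (B) is \eqref{contact}.

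\step{Step 3: in {\rm (B)}, if $v$ satisfies $({\rm H}_t)$ then so does $\phi$.}
This is where the two inequalities in \eqref{ref} are played against each other. Fix $A>0$, write $\xi=\xi_A$ and $\sigma=\sigma_t(A)>\tr A$, and define
$$
g(x,r):=\E\,\phi(x+r\xi)-\frac{\sigma r^2}2,\qquad \hat\phi(x):=\sup_{r\ge0}g(x,r).
$$
Since $\phi\le v$ and $v$ satisfies $({\rm H}_t)$, we have $\phi\le\hat\phi\le v$. As $\hat\phi$ is convex, it belongs to $\cC$. We shall prove that $J_{\hat\phi}\ge\kappa$ a.e. By maximality this gives $\hat\phi=\phi$, and then $g(\cdot,1)\le\phi$ is the desired inequality.

On $\{\hat\phi=\phi\}$ we have $J_{\hat\phi}=J_\phi\ge\kappa$ a.e. Let then $x$ be a point where $\hat\phi>\phi$ and $\hat\phi$ is twice differentiable. From $D^2u_0\le I$ we get
$$
g(x,r)\le u_0(x)+\sup(\phi-u_0)-\frac{(\sigma-\tr A)r^2}2,
$$
so the supremum is attained at some $r>0$. The function $g$ is smooth for $r>0$, and $g(\cdot,r)$ touches $\hat\phi$ from below at $x$. Setting $P:=\nabla\phi(x+r\xi)$, we find
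$$
\nabla\hat\phi(x)=\E P,\qquad D^2\hat\phi(x)\ge\E\,D^2\phi(x+r\xi),\qquad \E(P\cdot\xi)=\sigma r .
$$
Here the inequality uses that the singular part of the distributional Hessian of $\phi$ is nonnegative, and the last identity is $\partial_rg(x,r)=0$. Since $\E\xi=0$, the Cauchy-Schwarz inequality yields
$$
\E|P-\E P|^2\ge\frac{\sigma^2r^2}{\tr A}\ge r^2\tr A .
$$
We now use the concavity of $\log\det$, the bound $J_\phi\ge\kappa$, and \eqref{ref}:
\begin{align*}
\log\det D^2\hat\phi(x)&\ge\E\log\det D^2\phi(x+r\xi)\ge\log\kappa+\E\,W(P)-\E\,V(x+r\xi)\\
&\ge\log\kappa+W(\E P)+\tfrac12\E|P-\E P|^2-V(x)-\tfrac12r^2\tr A\\
&\ge\log\kappa+W(\nabla\hat\phi(x))-V(x).
\end{align*}
(The expectations are well defined, because $W$ is bounded below and $V$ lies below a quadratic polynomial.) Thus $J_{\hat\phi}(x)\ge\kappa$.

\step{Step 4: a good-$\lambda$ inequality.}
In this step and in the next one we fix $s>0$ and $w\in\cC$ with
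$$
m:=\M_w=e^h\mu_0,\qquad|h|\le s .
$$
Given $t>0$, let $v=v_t$ be the function provided by (A) with $\kappa=e^{9s}$, and let $E=E_t:=\{v>w\}$.

Let $\phi$ be obtained from $v$ by (B) with $\kappa=e^{-s}$. Since $w$ is a competitor, $\phi\ge w$. Moreover $\M_\phi\le e^{9s}\mu_0$ by (B), and $\phi$ satisfies $({\rm H}_t)$ by Step 3. By the minimality of $v$, we conclude that $\phi=v$. Hence
$$
\M_v=e^k\mu_0,\qquad -s\le k\le9s,\qquad\Phi(D^2v)\le t\quad\text{a.e.}
$$
Outside $E$ we have $k=h$ and $D^2v=D^2w$ a.e., and $\M_v(E)=m(E)$. All the estimates below are trivial if $m(E)=0$, so we assume that $m(E)>0$.

The function $k-h$ takes values in $[-2s,10s]$. The mean of $e^{k-h}$ on $E$ with respect to $m$ is one, and so is the mean of $e^{h-k}$ with respect to $\M_v$. Recall Hoeffding's lemma: $\log\E e^X\le\E X+\ell^2/8$ if $X$ takes values in an interval of length $\ell$. Combining it with \eqref{entropy}, used in both directions, we get
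\begin{align}
\int\cE\bigl(N(D^2w,D^2v)\bigr)\,dm&\le\int_E(h-k)\,dm\le\min\{2s,18s^2\}\,m(E),\label{ent1}\\
\int\cE\bigl(N(D^2v,D^2w)\bigr)\,d\M_v&\le\int_E(k-h)\,d\M_v\le18s^2\,m(E).\label{ent2}
\end{align}

We now discard two small subsets of $E$. Let $E':=E\cap\{|\log N(D^2w,D^2v)|\ge30s\}$. By \eqref{ent1}, \eqref{mat2} and Chebyshev's inequality,
$$
m(E')\le\frac{2+30s}{900s^2}\min\{2s,18s^2\}\,m(E)\le\frac{36+60}{900}\,m(E)\le\frac18m(E).
$$
Let $E'':=E\cap\{k=9s\}$. The function $e^{k-h}-1$ has zero $m$-integral on $E$. It is at least $-2s$ on $E$ and at least $8s$ on $E''$, so $m(E'')\le m(E)/4$.

By \eqref{mat1}, $\Phi(D^2w)\le t+30s$ a.e. outside $E'$. On the other hand, a.e. on $E\setminus(E'\cup E'')$ we have $\Phi(D^2v)=t$ by (A), and therefore $\Phi(D^2w)>t-30s$. We have proved that
\begin{equation}\label{good}
8\,m(\{\Phi(D^2w)>t+30s\})\le m(E_t)\le2\,m(\{\Phi(D^2w)>t-30s\})\qquad\forall\,t>0 .
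\end{equation}

\step{Step 5: higher integrability.}
For $s$ large, \eqref{good} alone gives only a small power of integrability. To go beyond the exponent one we use \eqref{ent2}, which requires the upper bound on $\M_v$ that was built into (A). Set
$$
Z:=1+\Psi(D^2w),\qquad Q(\tau):=\int(Z-\tau)_+\,dm .
$$
Let $\tau=e^t>1$, and let $b:=|(N(D^2v,D^2w)-I)_+|$, which vanishes a.e. outside $E_t$. By \eqref{mat1}, $Z\le\tau(1+b)$. Since $m\le e^{2s}\M_v$, it follows from \eqref{mat2}, \eqref{ent2} and the Cauchy-Schwarz inequality that
\begin{equation}\label{Q1}
Q(\tau)\le\tau\int_{E_t}b\,dm\le\tau\,(6se^s+36s^2e^{2s})\,m(E_t)\le42se^{3s}\,\tau\,m(E_t).
\end{equation}
In particular $Q(1)\le42se^{3s}$. On the other hand, for $\tau\ge e^{31s}$, \eqref{good} gives
\begin{equation}\label{Q2}
Q(\tau e^{-31s})-Q(\tau)\ge\int_{\tau e^{-31s}}^{\tau e^{-30s}}m(\{Z>r\})\,dr\ge\frac12se^{-31s}\,\tau\,m(E_t).
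\end{equation}
Hence, with $B:=84e^{34s}$, we have $Q(e^{31s}\tau)\le\frac B{1+B}Q(\tau)$ for all $\tau\ge1$. Iterating,
\begin{equation}\label{decay}
Q(\tau)\le2Q(1)\,\tau^{-\epsilon}\quad\forall\,\tau\ge1,\qquad\text{where}\quad\epsilon:=\frac{\log(1+1/B)}{31s}\in\Bigl[\frac{e^{-34s}}{2635\,s},\frac1s\Bigr].
\end{equation}
Thus, for $1<p\le1+\epsilon/2$,
\begin{equation}\label{Lp}
\int Z^p\,dm=1+p\,Q(1)+p(p-1)\int_1^\infty\tau^{p-2}Q(\tau)\,d\tau\le1+3p\,Q(1)\le Ce^{Cs}.
\end{equation}

So far we have only considered the pointwise Hessian, and we still have to exclude a singular part. By \eqref{Q2} and \eqref{decay}, $m(E_t)=O(e^{-(1+\epsilon)t})$ as $t\to\infty$. The functions $v_j$, $j\in\N$, are $C^{1,1}$ with $0\le D^2v_j\le e^jI$, and $v_{j+1}=v_j=w$ outside $E_j\cup E_{j+1}$. Therefore
$$
\sum_j\int\|D^2v_{j+1}-D^2v_j\|\,dm\le\sum_je^{j+1}\bigl(m(E_j)+m(E_{j+1})\bigr)<\infty .
$$
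The density of $m$ is locally bounded away from zero, so $D^2v_j$ converges in $L^1_{\rm loc}$. Also, the convex functions $v_j$ converge to $w$ locally in measure, hence locally uniformly. This proves that $w\in W^{2,1}_{\rm loc}$, and then $w\in W^{2,p}_{\rm loc}$ by \eqref{Lp}.

\step{Step 6: truncation.}
Assume that $G\equiv1$, so that $u^*$ is finite on $Y$ and $\M_u=F\mu_0$. For $s>0$ set
$$
R(s):=\int\frac{(F-e^{s/2})_+}{1-e^{-s/2}}\,d\mu_0+\int\frac{(e^{-s/2}-F)_+}{e^{s/2}-1}\,d\mu_0 .
$$
We claim that there is a sequence $w_j\in\cC$ such that
\begin{equation}\label{trunc}
e^{-s}\mu_0\le\M_{w_j}\le e^s\mu_0,\qquad\limsup_{j\to\infty}\rho(u,w_j)\le R(s).
\end{equation}

We begin with $f_j:=\max\{u\wedge(u_0+j),\,u_0-j\}\in\cC$. Let $y\in Y$ and $x\in\partial u^*(y)$. For $j$ large, the affine function $z\mapsto z\cdot y-u^*(y)$ lies below both $u$ and $u_0+j$, hence below $f_j$. Its value at $x$ is $u(x)$, and $u(x)\ge f_j(x)$ for $j$ large. So $f_j^*(y)=u^*(y)$ eventually. Thus $\rho(u,f_j)\to0$, and $\M_{f_j}\to F\mu_0$ in total variation.

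Next, let $g_j\ge f_j$ be given by (A) with $\kappa=e^s$ and $t=\infty$, and let $w_j\le g_j$ be given by (B) with $\kappa=e^{-s}$. The bounds on $\M_{w_j}$ are then clear. With $E:=\{g_j>f_j\}$, \eqref{contact} gives $\rho(f_j,g_j)=e^s\mu_0(E)=\M_{f_j}(E)$, so that
$$
(1-e^{-s/2})\,\rho(f_j,g_j)=(\M_{f_j}-e^{s/2}\mu_0)(E)\le(\M_{f_j}-e^{s/2}\mu_0)_+(\R^n).
$$
In the same way, with $\tilde E:=\{w_j<g_j\}$ we have $\rho(g_j,w_j)=e^{-s}\mu_0(\tilde E)=\M_{g_j}(\tilde E)$, and
$$
(e^{s/2}-1)\,\rho(g_j,w_j)=(e^{-s/2}\mu_0-\M_{g_j})(\tilde E)\le(e^{-s/2}\mu_0-\M_{f_j})_+(\R^n).
$$
For the last inequality, recall that $\M_{g_j}$ equals $e^s\mu_0$ on $E$ and $\M_{f_j}$ elsewhere. Adding these estimates proves \eqref{trunc}.

\step{Step 7: conclusion.}
We start with (i). As $T$ is invertible a.e., it sends $\frac{F}{G(T)}\mu_0$ to $\nu_0$. So, losing a factor $e^\delta$ in \eqref{est1}, we may assume that $G\equiv1$ and $|\log F|\le\delta$. Take $s:=2\delta$, so that $R(s)=0$. The functions $w_j$ in \eqref{trunc} then coincide with $u$ outside sets whose $\mu$-measure tends to zero, hence they converge to $u$ locally uniformly. Since
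$$
\coth(C_0\delta)-1=\frac{e^{-C_0\delta}}{\sinh(C_0\delta)}\le\frac{e^{-C_0\delta}}{C_0\delta}\le\frac\epsilon2
$$
when $C_0$ is large enough, Step 5 applies to each $w_j$ with $p=\coth(C_0\delta)$. Thus the $w_j$ are bounded in $W^{2,p}_{\rm loc}$, and $\int(1+\Psi(D^2w_j))^p\,d\mu\le Ce^{C\delta}$. Part (i) follows by weak lower semicontinuity, because $\Psi$ is convex.

To prove (ii), let $\lambda(t):=\mu(\{\Phi(D^2u)>t\})$. Apply \eqref{good} to $w_j$ at the level $t+30s$, use \eqref{transfer} twice, and let $j\to\infty$. This gives
$$
\lambda(t+60s)\le\frac14\lambda(t)+\frac54R(s)\qquad\forall\,s,t>0 .
$$
Choose $s=t/(60p)$, multiply by $pt^{p-1}$, and integrate over a bounded interval $(0,L)$. Since $(1+1/p)^p<3$, the first term on the right can be absorbed, and as $L\to\infty$ we obtain
\begin{equation}\label{final}
\|\Phi(D^2u)\|_{L^p(\mu)}^p\le15\,(60p)^p\int_0^\infty ps^{p-1}R(s)\,ds .
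\end{equation}
Write $h=\log F$ and $h=h^+-h^-$. Since $r\mapsto(1-e^{-r})/r$ is decreasing and $e^r-1\geq r$,
$$
R(s)\le\frac2s\int_{\{2h^+>s\}}h^+\,d\mu+\frac2s\int_{\{2h^->s\}}\min\{h^-,e^{-s/2}\}\,d\mu_0 .
$$
Moreover,
$$
\int_0^{2a}2a\,ps^{p-2}\,ds=\frac p{p-1}(2a)^p,\qquad\int_0^\infty2ps^{p-2}e^{-s/2}\,ds=\frac{p}{p-1}2^p\,\Gamma(p)\le\frac p{p-1}(2p)^p .
$$
Hence the integral in \eqref{final} is at most $\frac p{p-1}2^p\int|h_p|^p\,d(\mu+\mu_0)$, and \eqref{est2} follows.

Finally, $sR(s)\le2\|h_1\|_{L^1(\mu+\mu_0)}$, so the choice $s=t/60$ gives
$$
2t\lambda(2t)\le\frac12\,t\lambda(t)+300\,\|h_1\|_{L^1(\mu+\mu_0)}.
$$
Taking the supremum over $t\in(0,L)$ and letting $L\to\infty$ proves the weak type estimate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wiener}]
Let $F_n,G_n$ be the conditional expectations of $F,G$ given the first $n$ coordinates. They satisfy the same bounds, and they converge to $F,G$ in $L^1(\gamma)$. Let $\nabla u_n$ be the corresponding monotone map in $\R^n$, and let $\varphi_n:=u_n-|x|^2/2$, normalized to have zero mean. We regard $\varphi_n$ as a function on $\R^\N$, so that $T_n(x):=x+\nabla\varphi_n(x)$ sends $F_n\gamma$ to $G_n\gamma$.

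For $H>0$ we have $|H-I|\le\Psi(H)+\Psi(H^{-1})$, and $(D^2u_n)^{-1}=D^2u_n^*(\nabla u_n)$ a.e. Hence Theorem \ref{main}(i), applied to $u_n$ and to $u_n^*$, bounds $D^2\varphi_n$ in $L^p(\gamma)$ in terms of $\delta$ only. Also, the Monge-Amp\`ere equation in $\R^n$ reads
\begin{equation}\label{MAn}
\frac{F_n}{G_n(T_n)}=J_{u_n}={\det}_2(I+D^2\varphi_n)\exp\Bigl(\cL\varphi_n-\frac12|\nabla\varphi_n|^2\Bigr).
\end{equation}

The optimal cost between $F\gamma$ and $G\gamma$ is finite by Talagrand's inequality \cite{Tal}. By projection, it is at least the cost of $T_n$. The plans $({\rm id},T_n)_\#(F_n\gamma)$ are tight and the cost is lower semicontinuous, so all their limit points are optimal. By uniqueness \cite{FU04}, they converge to $({\rm id},T)_\#(F\gamma)$. As $F_n\to F$ in $L^1(\gamma)$, this implies that $T_n\to T$ in measure, for the product topology. Since $(T_n)_\#\gamma\le e^\delta\gamma$, approximating $G$ by bounded continuous functions shows that $G_n(T_n)\to G(T)$ in $L^1(\gamma)$. So $\log J_{u_n}$ is uniformly bounded and converges in $L^1(\gamma)$.

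For $l\geq n$ we apply \eqref{entropy} in $\R^l$ to $|x|^2/2+\varphi_n$ and $|x|^2/2+\varphi_l$. It shows that $\nabla\varphi_n$ is a Cauchy sequence in $L^2(\gamma)$, and that $\cE(N_{n,l})\to0$ in $L^1(\gamma)$ as $n,l\to\infty$, where $N_{n,l}:=N(I+D^2\varphi_n,I+D^2\varphi_l)$. Now
$$
|D^2\varphi_l-D^2\varphi_n|\le\|I+D^2\varphi_n\|\,\bigl(e^{|\log N_{n,l}|}-1\bigr),
$$
so by \eqref{mat2} the Hessians form a Cauchy sequence in measure. Being bounded in $L^p(\gamma)$, they converge in $L^q(\gamma)$ for $1<q<p$.

The Gaussian Poincar\'e inequality in $L^q$ holds for Hilbert-valued functions, with a constant depending only on $q$ \cite{Pis}. Applying it to the functions and to their gradients, we find that $\varphi_n$ is bounded in $W^{2,p}(\gamma)$ and converges in $W^{2,q}(\gamma)$. Its limit $\varphi$ belongs to $W^{2,p}(\gamma)$, and $T(x)=x+\nabla\varphi(x)$. Because $q>1$, the operator $\cL$ is continuous from $W^{2,q}(\gamma)$ to $L^q(\gamma)$ \cite{Mey}. Since ${\det}_2$ is continuous in the Hilbert-Schmidt norm, we can pass to the limit in \eqref{MAn} along a subsequence, and we obtain \eqref{MAW}.
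\end{proof}

\begin{rem}
Theorem \ref{main} also yields a global version of the $W^{2,p}$ estimate for continuous densities. Let $G\equiv1$, and let $\log F$ be bounded and uniformly continuous. Given $\delta>0$, the function $f(x):=\sup_z\{\log F(z)-L|x-z|^2/2\}$ satisfies $D^2f\ge-LI$ and $0\le f-\log F\le\delta$, provided $L$ is large. We can thus replace $\mu_0$ by the probability measure proportional to $e^f\mu_0$, and use Remark \ref{scaling}. It follows that, for every $p<\infty$, the integral $\int\|D^2u\|^p\,d\mu$ is bounded only in terms of $p$, of $\|\log F\|_\infty$, and of the modulus of continuity of $\log F$.
\end{rem}

\appendix

\section{Two counterexamples}

In both examples $\mu_0=\nu_0=\gamma$, $G\equiv1$, and $u=|x|^2/2+\varphi$ is uniformly convex with $\varphi\in C_c^\infty(\R^n)$. Then $\nabla u$ is the monotone map from $F\gamma$ to $\gamma$, where
$$
\log F=\log\det D^2u-x\cdot\nabla\varphi-\tfrac12|\nabla\varphi|^2=\cL\varphi-\cE(D^2u)-\tfrac12|\nabla\varphi|^2 .
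$$

We first show that the Hilbert-Schmidt norm cannot be improved. Fix $\theta\in C_c^\infty((-1,1))$ with $\theta'=1$ on $[-1/2,1/2]$, and set
$$
z:=\frac{|x|^2-n}{\sqrt n},\qquad\varphi:=\varepsilon\,\theta(z).
$$
We have $\cL z=-2z$ and $|D^2z|=2$, and $|\nabla z|^2\le8$ on $\{|z|\le1\}$. Hence $|\nabla\varphi|$, $|D^2\varphi|$ and $\cL\varphi$ are $O(\varepsilon)$ uniformly in $n$. For $\varepsilon$ small, the same is then true of $\log F$. On $\{|z|<1/2\}$, a set whose measure stays bounded below as $n\to\infty$, we have $D^2u-I=2\varepsilon n^{-1/2}I$. The Schatten $q$-norm of this matrix is $2\varepsilon n^{1/q-1/2}$, which is unbounded when $q<2$.

We now show that, for $n=2$ and $p>\coth(\delta/2)$, the quantity $\int\|D^2u\|^p\,d\mu$ can be arbitrarily large while $|\log F|\le\delta$. This is the threshold found in \cite{LYYZ}, and the construction is a standard staircase of laminates (cp. \cite{CFMM}).

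Suppose that $D^2u$ equals a diagonal matrix $A$ on a bounded open set $U$. Let $A=\alpha A_1+(1-\alpha)A_2$, where $\alpha\in(0,1)$ and $A_1,A_2$ differ only in the $i$-th diagonal entry. We add to $u$ the function $r^2\chi(x)g(x_i/r)$. Here $\chi\in C_c^\infty(U;[0,1])$ equals one on most of $U$, and $g$ is smooth and periodic, with $A_{ii}+g''$ lying between the two entries and equal to one of them on most of the period. As $r\to0$ the perturbation tends to zero in $C^1$, and the new Hessian stays within $O(r)$ of the segment $[A_1,A_2]$. Moreover, it equals $A_1$ on an open set of measure as close as we like to $\alpha|U|$.

Choose $k\in(1,e^\delta)$ with $p>\frac{k+1}{k-1}$, and let $\eta>0$ be small. Starting from ${\rm diag}(a,1/a)$, split the first entry into $(1+\eta)a$ and $a/k$. Where it has become $(1+\eta)a$, split the second entry into $\frac1{(1+\eta)a}$ and $\frac k{(1+\eta)a}$. Along both segments the determinant stays in $[1/k,k]$. We reach a matrix of the initial form, with $(1+\eta)a$ in place of $a$, on a proportion of $U$ as close as we like to
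$$
\beta:=\frac{k-1}{k(1+\eta)-1}\cdot\frac{k-1-\eta}{k-1}=1-\frac{k+1}{k-1}\,\eta+O(\eta^2).
$$
Hence $\beta(1+\eta)^p>1$ for $\eta$ small. We repeat this procedure $j$ times, starting from $u=|x|^2/2$ on the unit ball. If the errors are chosen small enough, then $|\log F|\le\delta$, while
$$
\int\|D^2u\|^p\,d\mu\ge c(\delta)\,\bigl(\beta(1+\eta)^p\bigr)^j\longrightarrow\infty\qquad\text{as }j\to\infty .
$$

\end{document}
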